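\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[theor]{Definition}
\newtheorem{example}[theor]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theor]{Remark}
\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\VV{{\mathbb V}}
\def\Ga{{\mathbb G}_a}
\def\Gm{{\mathbb G}_m}
\def\pp{{\mathsf p}}
\def\qq{{\mathsf q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Wild automorphisms of affine toric varieties]{Wild automorphisms of affine toric varieties and free quotients of automorphism groups}
\author{Claude}
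\date{Autonomous unpublished manuscript}

\begin{abstract}
Arzhantsev and Gaifullin defined tame and wild automorphisms of an affine toric variety and found a wild automorphism of the three-dimensional quadratic cone. We prove that a non-degenerate affine toric variety has a wild automorphism if and only if its dimension is at least three. In this case the automorphism group is not even generated by all its algebraic subgroups. More generally, let an affine variety of dimension $n\ge3$ carry two actions of the additive group whose common invariants have transcendence degree $n-2$. We show that its automorphism group maps onto a free group whose rank is the cardinality of the ground field. This applies to all affine spherical varieties of dimension at least three, except for tori and products of a torus with a line.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an affine toric variety over an algebraically closed field $\KK$ of characteristic zero. Assume that $X$ is non-degenerate, that is, $\KK[X]^\times=\KK^\times$. The Cox ring of $X$ is a polynomial algebra $\KK[y_1,\dots,y_m]$ graded by $\Cl(X)$, see \cite{Cox}. By a theorem of Arzhantsev and Gaifullin \cite[Th.~5.1]{AG}, all automorphisms of $X$ are induced by automorphisms of this algebra that normalize the grading. Among the latter, consider the linear maps and the maps that add to one variable a polynomial in the others. Their images generate the subgroup of {\it tame} automorphisms of $X$, and the remaining automorphisms are {\it wild}. It is proved in \cite[Th.~6.1]{AG} that the cone $x_1x_4=x_2x_3$ has a wild automorphism.

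Shestakov and Umirbaev \cite{SU} proved that Nagata's automorphism of $\KK^3$ is wild. As noted in \cite{AG}, this gives wild automorphisms of some cyclic quotients of $\KK^3$. Trushin \cite{Tr} found all $\ZZ$-gradings of $\KK[y_1,y_2,y_3]$ that admit graded-wild automorphisms, and Lamy and V\'en\'ereau \cite{LV} obtained wild automorphisms of the smooth quadric threefold. Toric surfaces, on the contrary, satisfy an analogue of Jung's theorem \cite{AZ}.

We answer the question for all non-degenerate affine toric varieties: {\it $X$ has a wild automorphism if and only if $\dim X\ge3$} (Theorem~\ref{ttoric}). The affine spaces are included; for $\KK^n$ with $n\ge4$ the question is listed as open in \cite{Ku}. The wild automorphism of \cite{AG} belongs to a $\Ga$-subgroup, and we find wild automorphisms of this kind on every $X$ of dimension at least three. We also find automorphisms that are not products of elements of any algebraic subgroups.

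The last assertion comes from a theorem that needs neither a torus action nor normality. {\it Suppose that an irreducible affine variety $X$ of dimension $n\ge3$ has two $\Ga$-actions whose common regular invariants have transcendence degree $n-2$. Then $\Aut(X)$ maps onto a free group of rank $|\KK|$} (Theorem~\ref{tfree}). The kernel contains all algebraic subgroups, and the rank is the largest possible. The hypothesis holds whenever a unipotent group acts on $X$ with an orbit of dimension at least two. For spherical varieties of dimension at least three we obtain a complete classification (Theorem~\ref{tsph}).

These results may be compared with two others. Blanc and Dubouloz \cite{BD2} constructed affine surfaces whose automorphism group, taken modulo all algebraic subgroups, contains a free group of uncountable rank. Perepechko \cite{Pe} proved that if all nontrivial $\Ga$-actions on $X$ have the same invariants, then the neutral component of $\Aut(X)$ is a union of algebraic subgroups.

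Let us describe the method. In Sections~\ref{sdeg} and~\ref{shom} we introduce rigid degree functions on $\KK[X]$. Each of them divides the locally nilpotent derivations into classes, as a vertex divides a tree into branches. Two derivations are separated by a finite chain of such functions, and reading this chain as a word gives a homomorphism to a free group. In Section~\ref{sfree} we compute its values on explicit commutators. Section~\ref{storic} deals with toric and spherical varieties. A result on surfaces is proved in the last section.

Passing to leading terms of locally nilpotent derivations is the technique of Kaliman and Makar-Limanov \cite{KML}. The homomorphism is modelled on those obtained for Cremona groups by recording special links \cite{BLZ,BSY}. Free quotients of $\mathrm{SL}_2$ over polynomial rings \cite{GMV} are another precedent. Conjugation by a map with a pole goes back to Nagata's example.

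\section{Degree functions and directions}\label{sdeg}

By an LND we mean a nonzero locally nilpotent derivation of a domain $B$ containing $\mathbb Q$. We use the following facts, see \cite[Ch.~1]{Fr}. The kernel of an LND $D$ is factorially and algebraically closed in $B$. Put $\deg_Df=\max\{k: D^kf\ne0\}$, and let $s$ be an element with $\deg_Ds=1$. Then the localization of $B$ at $\Ker D\setminus\{0\}$ is a polynomial algebra in $s$ over the quotient field of $\Ker D$, and $\deg_D$ is the degree in $s$. Multiplying $D$ by a nonzero element of its kernel gives an LND with the same kernel and the same degree.

A {\it degree function} is a map $\delta\colon B\setminus\{0\}\to\ZZ$ such that $\delta(fg)=\delta(f)+\delta(g)$ and $\delta(f+g)\le\max(\delta(f),\delta(g))$, where $\delta(0)=-\infty$. We write $\gr_\delta B$ for the associated graded domain and $\bar f$ for the leading form of $f$. If $D$ is an LND and $\delta(Df)-\delta(f)$ is bounded above, then the leading term $\bar D$ of $D$ is a homogeneous LND of $\gr_\delta B$, and
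\begin{equation}\label{elead}
\deg_{\bar D}\bar f\le\deg_Df .
\end{equation}

Let $L$ be a field of characteristic zero. Consider a sublattice $M\subseteq\ZZ^2$ of finite index $d$ that projects onto each of the two factors $\ZZ$. It meets each axis in $d\ZZ$. Put $\Sigma=M\cap\ZZ^2_{\ge0}$, and let $L[\Sigma]\subseteq L[U,V]$ be the span of the monomials $U^iV^j$, $(i,j)\in\Sigma$. We grade this algebra by total degree.

\begin{lemma}\label{lhom}
Every homogeneous LND of $L[\Sigma]$ has the form $c\,\ell^p\,\partial/\partial\ell'$, where $\ell,\ell'$ is a basis of the space of linear forms in $U,V$, $c\in L^\times$ and $p\ge0$.
\end{lemma}

\begin{proof}
The algebra $L[\Sigma]$ consists of the invariants of the group $\mathrm{Hom}(\ZZ^2/M,\Gm)$, which acts freely on the punctured plane. Hence the derivation extends to a homogeneous derivation of $L[U,V]$. The extension is locally nilpotent, because $L[U,V]$ is integral over $L[\Sigma]$, see \cite{Va}. By Rentschler's theorem \cite{Re}, its kernel is generated by a variable $\ell$ of $L[U,V]$. The kernel is graded, so we may take $\ell$ homogeneous, and then $\ell$ is linear. The assertion follows.
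\end{proof}

We call the kernels of homogeneous LNDs of $L[\Sigma]$ {\it directions}. Thus a direction has the form $L[\Sigma]\cap L[\ell]$. Two different directions intersect in $L$. If $f_1,f_2$ are nonconstant homogeneous elements of different directions, then $L[\Sigma]$ is a finite module over $L[f_1,f_2]$.

There are always the directions $L[V^d]$ and $L[U^d]$. The homogeneous LNDs with kernel $L[V^d]$ are $cV^p\partial/\partial U$ with $(-1,p)\in M$. Here $\gcd(p,d)=1$, since $(-1,p)$ and $(0,d)$ generate $M$. A further direction contains a power of $U+cV$, $c\neq0$, so it can exist only if $(-1,1)\in M$.

\begin{de}
Let $\delta$ be a non-negative degree function on an $L$-algebra $C$ such that $\gr_\delta C$ is isomorphic, as a graded $L$-algebra, to some $L[\Sigma]$. An LND $P$ of $C$ is {\it adapted} to a direction $\xi$ if $\deg_Pf\le\delta(f)$ for all $f\ne0$, and the inequality is strict whenever $\bar f\in\xi\setminus L$. The function $\delta$ is {\it toric} if every direction has an adapted LND.
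\end{de}

\begin{prop}\label{psurf}
Let $C$ be a normal finitely generated two-dimensional domain over $L$, and let $P,E$ be LNDs of $C$ with $\Ker P\cap\Ker E=L$. Then there are a toric degree function $\delta$ with $\gr_\delta C=L[\Sigma]$ and an LND $Q$ of $C$ such that
\begin{enumerate}
\item[(a)] $P$ is adapted to $L[V^d]$ and $Q$ is adapted to $L[U^d]$;
\item[(b)] for every $m=(i,j)\in\Sigma$ there is $e_m\in C$ with $\bar e_m=U^iV^j$, $\deg_Pe_m=i$ and $\deg_Qe_m=j$.
\end{enumerate}
Moreover, an ideal of $C$ that has nonzero intersections with both $\Ker P$ and $\Ker E$ is of finite codimension.
\end{prop}

The proof is given in Section~\ref{sapp}.

\section{A homomorphism to a free group}\label{shom}

Let $A$ be a finitely generated $\KK$-domain of dimension $n$. For a non-negative degree function $\delta$ on $A$, the subalgebra $R_\delta=\{f:\delta(f)\le0\}$ is factorially and algebraically closed in $A$. Denote its quotient field by $L_\delta$. The function $\delta$ extends to $C_\delta=L_\delta\otimes_{R_\delta}A$, and $\gr_\delta C_\delta=L_\delta\otimes_{R_\delta}\gr_\delta A$.

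\begin{de}
The function $\delta$ is {\it rigid} if it is toric on the $L_\delta$-algebra $C_\delta$ and every LND of $\gr_\delta A$ annihilates $R_\delta$.
\end{de}

Let $\delta$ be rigid. Then $R_\delta$ has transcendence degree $n-2$. An LND of $C_\delta$ preserves $A$ after multiplication by a suitable element of $R_\delta$. We make such multiplications tacitly, since the constructions of this section depend only on kernels.

For any LND $D$ of $A$, the difference $\delta(Df)-\delta(f)$ is bounded above. Indeed, $D$ extends to a derivation of $C_\delta$, the set $D(L_\delta)$ lies in a finite-dimensional $L_\delta$-subspace, and $\gr_\delta C_\delta$ is finitely generated over $L_\delta$. By rigidity, $\bar D$ extends to a homogeneous LND of $\gr_\delta C_\delta$. We call its kernel the {\it direction of $D$ at $\delta$} and denote it by $\xi_\delta(D)$.

For every LND $D$ of $A$ fix a transcendence basis of $\Ker D$, and let $f_D$ be the product of its $n-1$ elements. Then $\delta(f_D)>0$ and $\bar f_D\in\xi_\delta(D)$ for all rigid $\delta$. In particular, $\xi_\delta(D)$ depends only on $\Ker D$.

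Let $P_\xi$ be adapted to $\xi$. Lemma~\ref{lhom} and~\eqref{elead} give the basic inequality
\begin{equation}\label{ekey}
\deg_{P_\xi}f<\delta(f)\le\deg_Ef\qquad\text{if }\ \bar f\in\xi\setminus L_\delta\ \text{ and }\ \xi_\delta(E)\ne\xi .
\end{equation}
It shows, in particular, that $\xi_\delta(P_\xi)=\xi$. For two LNDs $D,E$ of $A$ put
$$
S(D,E)=\{\delta\ \text{rigid}:\ \xi_\delta(D)\ne\xi_\delta(E)\}.
$$

\begin{lemma}\label{ladj}
Let $\delta$ be rigid, and let $P,Q$ be adapted to different directions $\xi,\eta$ at $\delta$. Then $S(P,Q)=\{\delta\}$.
\end{lemma}

\begin{proof}
Clearly $\delta\in S(P,Q)$. Suppose that $P$ and $Q$ have different directions $\xi',\eta'$ at a rigid $\delta'$. Both derivations annihilate $R_\delta$, so the $\delta'$-leading forms of elements of $R_\delta$ lie in $\xi'\cap\eta'$. Hence $R_\delta\subseteq R_{\delta'}$. Comparing transcendence degrees, we get $R_\delta=R_{\delta'}$ and $C_\delta=C_{\delta'}=:C$.

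Put $v=f_P$ and $u=f_Q$, and let $P'$ be adapted to $\xi'$. By~\eqref{ekey} for $\delta'$,
$$
\deg_{P'}v<\delta'(v)\le\deg_Qv\le\delta(v).
$$
Now~\eqref{ekey} for $\delta$ forces $\xi_\delta(P')=\xi$, and then it gives $\delta(u)\le\deg_{P'}u\le\delta'(u)$. Interchanging $P$ and $Q$, we conclude that $\delta$ and $\delta'$ agree on $u$ and on $v$.

Choose $c_1,\dots,c_r\in C$ whose leading forms generate $\gr_\delta C$ as a module over $L_\delta[\bar u,\bar v]$. Every $f\in C$ is an $L_\delta$-linear combination of elements $u^iv^jc_k$ of $\delta$-degree at most $\delta(f)$. So $\delta'-\delta$ is bounded above. Applying this to the powers of $f$, we obtain $\delta'\le\delta$. The same argument gives $\delta\le\delta'$.
\end{proof}

Thus, if $\delta\ne\delta'$ are rigid, all LNDs adapted to directions at $\delta'$ have one and the same direction at $\delta$. Denote it by $\xi_\delta(\delta')$.

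\begin{lemma}\label{lmon}
If $\xi_\delta(D)\ne\xi_\delta(\delta')$, then $\delta(f_D)<\delta'(f_D)$.
\end{lemma}

\begin{proof}
Let $P'$ be adapted to $\xi_{\delta'}(D)$. Applying~\eqref{ekey} to $\delta$ and then to $\delta'$, we get $\delta(f_D)\le\deg_{P'}f_D<\delta'(f_D)$.
\end{proof}

\begin{lemma}\label{lfin}
The set $S(D,E)$ is finite, and the map $\delta\mapsto\delta(f_D)$ is injective on it. If $\delta,\delta'\in S(D,E)$ and $\delta(f_D)<\delta'(f_D)$, then
$$
\xi_{\delta'}(\delta)=\xi_{\delta'}(D),\qquad \xi_\delta(\delta')=\xi_\delta(E),\qquad \delta'(f_E)<\delta(f_E).
$$
\end{lemma}

\begin{proof}
Take $\delta\ne\delta'$ in $S(D,E)$ with $\delta(f_D)\le\delta'(f_D)$. We use Lemma~\ref{lmon} four times. First, $\xi_{\delta'}(\delta)=\xi_{\delta'}(D)$. This direction differs from $\xi_{\delta'}(E)$, so $\delta'(f_E)<\delta(f_E)$. Hence $\xi_\delta(\delta')=\xi_\delta(E)$. This direction differs from $\xi_\delta(D)$, so $\delta(f_D)<\delta'(f_D)$. Finally, $0<\delta(f_D)\le\deg_Ef_D$ on $S(D,E)$ by~\eqref{ekey}.
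\end{proof}

We order $S(D,E)$ by the values $\delta(f_D)$. The order on $S(E,D)$ is then the opposite one.

A {\it letter} is an isomorphism class of pairs $(R,Z)$, where $R$ is a $\KK$-subalgebra of $A$ and $Z$ is a subset of $\Spec R$. Let $\mathfrak F$ be the free group on the set of letters. For a rigid $\delta$ and an LND $D$, consider the $R_\delta$-algebra $\xi_\delta(D)\cap\gr_\delta A$. Let $Z$ be the set of points of $\Spec R_\delta$ over which its fiber is not reduced, and denote the class of $(R_\delta,Z)$ by $[\delta,D]$. Define
$$
W(D,E)=\prod_{\delta\in S(D,E)}[\delta,D]^{-1}[\delta,E]\ \in\ \mathfrak F,
$$
where the factors are taken in increasing order. The group $\Aut(A)$ acts on degree functions and on LNDs by $\gamma\cdot\delta=\delta\circ\gamma^{-1}$ and $\gamma\cdot D=\gamma D\gamma^{-1}$. By Lemma~\ref{lfin} the order on $S(D,E)$ does not depend on the choice of $f_D$, so $W(\gamma\cdot D,\gamma\cdot E)=W(D,E)$.

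\begin{prop}\label{pcoc}
For any LNDs $D,E,F$ one has $W(D,E)W(E,F)=W(D,F)$. Consequently, for any LND $P$ the map $\Phi(\gamma)=W(P,\gamma\cdot P)$ is a homomorphism $\Aut(A)\to\mathfrak F$.
\end{prop}

\begin{proof}
Let $S_0$ be the set of rigid functions at which $D,E,F$ have three different directions. Let $S_D$ be the set of those at which $E$ and $F$ have the same direction and $D$ has another one. Define $S_E$ and $S_F$ similarly. Then $S(D,E)=S_D\sqcup S_0\sqcup S_E$.

Let $\delta$ precede $\delta'$ in $S(D,E)$. If $\delta\notin S_D$ and $\delta'\notin S_E$, then Lemma~\ref{lfin} gives $\xi_\delta(F)\ne\xi_\delta(\delta')$ and $\xi_{\delta'}(F)\ne\xi_{\delta'}(\delta)$. This contradicts Lemma~\ref{lmon}. Therefore $S_0$ has at most one element $\delta_0$, and the three parts of $S(D,E)$ come in the order $S_D,S_0,S_E$. Put
$$
w_D=\Bigl(\prod_{\delta\in S_D}[\delta,D]^{-1}[\delta,E]\Bigr)[\delta_0,D]^{-1},
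$$
where $S_D$ is ordered by $\delta(f_D)$ and the last factor is omitted if $S_0$ is empty. This word does not change if $E$ is replaced by $F$. Define $w_E$ and $w_F$ in the same way. Then $W(D,E)=w_Dw_E^{-1}$, and likewise $W(E,F)=w_Ew_F^{-1}$ and $W(D,F)=w_Dw_F^{-1}$. This proves the first assertion. The second follows from the invariance of $W$.
\end{proof}

\section{Free quotients of automorphism groups}\label{sfree}

\begin{theor}\label{tfree}
Let $X$ be an irreducible affine variety of dimension $n\ge3$. Suppose that $\KK[X]$ has LNDs $P$ and $E$ such that $\Ker P\cap\Ker E$ has transcendence degree $n-2$. Then there is a homomorphism of $\Aut(X)$ onto a free group of rank $|\KK|$. Its kernel contains all algebraic subgroups of $\Aut(X)$.
\end{theor}

\begin{proof}
The neutral component of an algebraic subgroup has finite index and is generated by copies of the divisible groups $\Ga$ and $\Gm$. A free group has no nontrivial finite or divisible subgroups, so the last assertion is automatic. Subgroups of $\mathfrak F$ are free, and $|\Aut(X)|\le|\KK|$. Thus it suffices to show that the image of $\Phi$ cannot be generated by fewer than $|\KK|$ elements. Until the last step we assume that $A=\KK[X]$ is normal.

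\smallskip
{\it Preparation.} Put $R=\Ker P\cap\Ker E$, let $L$ be its quotient field, and let $C=L\otimes_RA$. Take $\delta$, $Q$ and $e_m$ from Proposition~\ref{psurf}. The restriction of $\delta$ to $A$ has $R_\delta=A\cap L=R$. Multiplying $P$ and $Q$ by elements of their kernels, we may assume that they preserve $A$ and that their leading terms on $L[\Sigma]$ are
$$
\bar P=cV^p\frac{\partial}{\partial U},\qquad \bar Q=c'U^q\frac{\partial}{\partial V},\qquad c,c'\in L^\times,\quad p,q\ge2.
$$

Fix generators $m_1,\dots,m_l$ of $\Sigma$ and replace every $e_m$ by a product of the $e_{m_i}$ with the same leading form. Property~(b) is preserved. There is a nonconstant $h\in R$ such that
\begin{enumerate}
\item[(h1)] $c$ and $c'$ are invertible elements of $R_h$;
\item[(h2)] the $e_m$ form a basis of $A_h$ over $R_h$;
\item[(h3)] $h$ is divisible in $R$ by all elements of a transcendence basis of $R$.
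\end{enumerate}
Only (h2) needs a comment. The relations among the $m_i$ follow from finitely many of them. For each of these, the difference of the two corresponding products of the $e_{m_i}$ is an $L$-linear combination of elements $e_m$ of smaller degree. Choose $h$ so that the coefficients lie in $R_h$, the $e_{m_i}$ lie in $A_h$, and generators of $A$ lie in $R_h[e_{m_1},\dots,e_{m_l}]$. Then (h2) follows by induction on the degree. Any nonconstant multiple of $h$ in $R$ has the same properties.

Let $\gamma\in\Aut_L(C)$. The function $\gamma\cdot\delta$ is toric on $C$, and the LNDs $\gamma\cdot P$ and $\gamma\cdot Q$ are adapted to two different directions. The map $\gamma^{-1}$ identifies $\gr_{\gamma\cdot\delta}A$ with the $R$-algebra
$$
G(\gamma)=\gr_\delta(\gamma^{-1}A)\subseteq L[\Sigma].
$$
Denote by $Z_P(\gamma)$ and $Z_Q(\gamma)$ the sets of points of $\Spec R$ over which the algebras $G(\gamma)\cap L[V^d]$ and $G(\gamma)\cap L[U^d]$, respectively, have non-reduced fibers. For $r\in R$ let $\VV(r)\subseteq\Spec R$ be its zero set. By (h2), the sets $Z_P=Z_P(1)$ and $Z_Q=Z_Q(1)$ lie in $\VV(h)$. Note also that for $r\in R\setminus\{0\}$ and $\theta\in\Aut_L(C)$,
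\begin{equation}\label{eloc}
G(\theta\gamma)_r=G(\gamma)_r\qquad\text{if }\ \theta(A_r)=A_r .
\end{equation}

\smallskip
{\it Rigid functions.} They arise from exponentials with poles.

\begin{lemma}\label{lgr}
Let $a,b\in\KK[h]$ be nonzero coprime polynomials, and let $\gamma=\exp(a^{-1}bP)$. Then
$$
G(\gamma)_h=\bigoplus_{(i,j)\in\Sigma}R_h\,g_{ij},\qquad g_{ij}=a^{\,i-\lfloor j/p\rfloor}U^iV^j .
$$
\end{lemma}

\begin{proof}
Consider the elements $P^ke_{(r,j)}$ with $(r,j)\in\Sigma$, $j<p$ and $0\le k\le r$. Up to units of $R_h$, their leading forms are $U^{r-k}V^{j+kp}$, and every monomial of $L[\Sigma]$ occurs exactly once. So they form a basis of $A_h$ over $R_h$. Since $P^{r+1}e_{(r,j)}=0$, the elements with fixed $(r,j)$ span a $P$-stable direct summand.

Identify this summand with the module of polynomials of degree at most $r$ in a variable $y$, so that $e_{(r,j)}=y^r$ and $P=d/dy$. As $p\ge2$, the leading form of a polynomial is determined by its {\it lowest} power of $y$. Put $t=b/a$. The map $\gamma^{-1}$ takes the summand to the module of forms of degree $r$ in $y-t$ and $1$ with coefficients in $R_h$. Choose $a',b'\in\KK[h]$ with $aa'+bb'=1$. The elements
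$$
ay=a(y-t)+b,\qquad a^{-1}-b'y=-b'(y-t)+a'
$$
are obtained from $y-t$ and $1$ by a matrix with determinant one. Hence this module has the basis $(ay)^i(a^{-1}-b'y)^k$, $i+k=r$. The lowest term of such an element is $a^{i-k}y^i$, so its leading form is $g_{i,j+kp}$ up to a unit. We have found a basis of $\gamma^{-1}A_h$ whose leading forms are the linearly independent elements $g_{ij}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lrig}
Let $\lambda_1\ne\lambda_2$ be roots of a nonzero $a\in\KK[h]$, and let $r\in\KK[h]$ vanish at neither of them. If $\gamma\in\Aut_L(C)$ and $G(\gamma)_r=\bigoplus R_r\,g_{ij}$, then $\gamma\cdot\delta$ is rigid on $A$.
\end{lemma}

\begin{proof}
Let $D$ be an LND of $G=G(\gamma)$. By (h3) it suffices to show that $Dh=0$. Suppose not. A localization of $G$ is a polynomial algebra $F[s]$ over a field, in which $h$ has degree $k>0$. One of the polynomials $h-\lambda_1$, $h-\lambda_2$ has a simple irreducible factor. Indeed, otherwise each of them would share a factor of degree at least $k/2$ with $dh/ds$. So for some $\lambda\in\{\lambda_1,\lambda_2\}$ a local ring of $G$ is a discrete valuation ring with uniformizer $h-\lambda$. The element $r$ is invertible in it. Therefore one of the local rings of $B=G_r/(h-\lambda)$ is a field.

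The algebra $B$ is free over $R_r/(h-\lambda)$ with basis $g_{ij}$. In $B$ the product $g_{ij}g_{i'j'}$ equals $g_{i+i',j+j'}$ if the remainders of $j$ and $j'$ modulo $p$ have sum less than $p$, and it is zero otherwise. So the remainder of $j$ defines a $\ZZ$-grading $B=B_0\oplus\dots\oplus B_{p-1}$. Choose $(i,1)\in\Sigma$. The element $g_{i1}\in B_1$ is nilpotent, and multiplication by it is injective on $B_0$. Hence its annihilator consists of nilpotents, and $g_{i1}$ is nonzero in every local ring of $B$. This is a contradiction.
\end{proof}

Both lemmas remain true with the roles of $P$ and $Q$ interchanged.

\smallskip
{\it Commutators.} For $f\in A$, the expressions
$$
\exp(\tau P)\,Q\exp(-\tau P)f\qquad\text{and}\qquad\exp(\tau Q)\,P\exp(-\tau Q)f
$$
belong to $A[\tau]$. Let $N\ge1$ bound their degrees in $\tau$ for $f$ in a finite set of generators of $A$. For nonzero coprime $a,b\in\KK[h]$ put
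\begin{equation}\label{eg}
\alpha=\exp(a^{-1}b^NP),\qquad\beta=\exp(b^{-1}a^NQ),\qquad g=\alpha\beta\alpha^{-1}\beta^{-1}.
\end{equation}
The LND $Q'=a^N(\alpha\cdot Q)$ preserves $A$. So $\alpha\beta\alpha^{-1}=\exp(b^{-1}Q')$ and $\beta$ are automorphisms of $A_b$, and hence so is $g$. Similarly, $g$ is an automorphism of $A_a$. Since $A_a\cap A_b=A$, we get $g\in\Aut(A)$.

Denote by $\pp_a$ and $\qq_b$ the letters represented by $(R,Z_P\cup\VV(a))$ and $(R,Z_Q\cup\VV(b))$. In particular, $\pp_1$ and $\qq_1$ are the classes of $(R,Z_P)$ and $(R,Z_Q)$.

\begin{lemma}\label{lword}
Suppose that each of $a,b$ has at least two distinct roots and $a(0)b(0)\ne0$. Then
$$
\Phi(g)=\pp_a^{-1}\qq_1\cdot\qq_b^{-1}\pp_a\cdot\pp_1^{-1}\qq_b\cdot W(Q,P).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lgr}, the algebra $G(\alpha)_h\cap L[U^d]=R_h[a^dU^d]$ has reduced fibers. The algebra $G(\alpha)_h\cap L[V^d]$ has non-reduced fibers exactly over $\VV(a)$: there $g_{0d}$ is a nonzero nilpotent, because $p$ does not divide $d$. Further, $G(\alpha)_a=G(1)_a$ by~\eqref{eloc}. Since $a$ and $h$ generate the unit ideal, we obtain $Z_P(\alpha)=Z_P\cup\VV(a)$ and $Z_Q(\alpha)=Z_Q$. Likewise, $Z_P(\beta)=Z_P$ and $Z_Q(\beta)=Z_Q\cup\VV(b)$.

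Put $\gamma_1=\alpha$, $\gamma_2=\alpha\beta=g\beta\alpha$ and $\gamma_3=\alpha\beta\alpha^{-1}=g\beta$. By~\eqref{eloc},
$$
G(\gamma_2)_a=G(\beta)_a,\qquad G(\gamma_2)_b=G(\alpha)_b,\qquad G(\gamma_3)=G(\beta).
$$
Hence $Z_P(\gamma_2)=Z_P\cup\VV(a)$ and $Z_Q(\gamma_2)=Z_Q\cup\VV(b)$. The three functions $\gamma_i\cdot\delta$ are rigid by Lemmas~\ref{lgr} and~\ref{lrig}; take $r=h$ for $i=1,3$ and $r=hb$ for $i=2$. Now Lemma~\ref{ladj} gives
\begin{gather*}
W(\gamma_1\cdot P,\gamma_1\cdot Q)=\pp_a^{-1}\qq_1,\qquad
W(\gamma_2\cdot Q,\gamma_2\cdot P)=\qq_b^{-1}\pp_a,\\
W(\gamma_3\cdot P,\gamma_3\cdot Q)=\pp_1^{-1}\qq_b.
\end{gather*}
Since $\alpha$ commutes with $P$ and $\beta$ commutes with $Q$, we have
$$
P=\gamma_1\cdot P,\quad\gamma_1\cdot Q=\gamma_2\cdot Q,\quad\gamma_2\cdot P=\gamma_3\cdot P,\quad\gamma_3\cdot Q=g\cdot Q.
$$
It remains to use Proposition~\ref{pcoc} and the equality $W(g\cdot Q,g\cdot P)=W(Q,P)$.
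\end{proof}

\begin{lemma}\label{lmany}
Let $\Omega$ be a set of fewer than $|\KK|$ letters, and let $\Delta\subset\KK$ be finite. There is $a\in\KK[h]$ with at least two distinct roots and no roots in $\Delta$ such that $\pp_a\notin\Omega$. The same holds for the letters $\qq_a$.
\end{lemma}

\begin{proof}
Fix $\lambda_1\ne\lambda_2$ outside $\Delta$. Consider the polynomials $a=\prod_{\lambda\in\Lambda}(h-\lambda)$, where $\Lambda\subset\KK\setminus\Delta$ is finite and contains $\lambda_1,\lambda_2$. Fix one of them, $a_0$. We claim that those with $\pp_a=\pp_{a_0}$ have bounded degrees and form an at most countable set. The first property proves the lemma for countable $\KK$, and the second for uncountable $\KK$.

By the unit theorem \cite{Sa}, the group $\Gamma=(A_{ha_0})^\times/\KK^\times$ is finitely generated. If $\pp_a=\pp_{a_0}$, then an automorphism $\theta$ of $R$ carries $\VV(a)$ into $\VV(ha_0)$. So $y=\theta(h)$ is nonconstant, and $y-\lambda$ is invertible in $A_{ha_0}$ for all $\lambda\in\Lambda$. The elements $y-\lambda$, $\lambda\in\KK$, are multiplicatively independent modulo constants. Hence at most $\mathrm{rk}\,\Gamma$ of them are invertible. This bounds $|\Lambda|$ and leaves finitely many sets $\Lambda$ for each $y$.

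Finally, $y$ is determined by the classes of $y-\lambda_1$ and $y-\lambda_2$ in the countable group $\Gamma$. Indeed, if $y'-\lambda_i=c_i(y-\lambda_i)$ with $c_i\in\KK^\times$ for $i=1,2$, then subtraction gives $c_1=c_2=1$.
\end{proof}

Suppose that the elements $g$ of Lemma~\ref{lword} are mapped by $\Phi$ into a subgroup with fewer than $|\KK|$ generators. This subgroup lies in the group generated by a set $\Omega$ of fewer than $|\KK|$ letters. Add to $\Omega$ the letters $\pp_1$, $\qq_1$ and those occurring in $W(Q,P)$. By Lemma~\ref{lmany}, we can choose first $a$ and then $b$, satisfying the conditions of Lemma~\ref{lword}, so that $\pp_a\notin\Omega$ and $\qq_b\notin\Omega\cup\{\pp_a\}$. Erasing the letters of $\Omega$ turns $\Phi(g)$ into $\pp_a^{-1}\qq_b^{-1}\pp_a\qq_b\ne1$. This contradiction proves the theorem for normal $X$.

\smallskip
{\it Non-normal varieties.} Let $A$ be the normalization of $A_0=\KK[X]$. Then $\Aut(A_0)\subseteq\Aut(A)$, and $P,E$ extend to LNDs of $A$. Their kernels are different, so the common kernel $R$ has transcendence degree $n-2$ and is algebraic over $R\cap A_0$. The conductor $I$ of $A$ into $A_0$ is stable under $P$ and $E$, and therefore has nonzero intersections with their kernels. By Proposition~\ref{psurf}, the ideal $IC$ has finite codimension, so $I\cap\Ker Q\ne0$.

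Thus in the preparation step we may multiply $P$ and $Q$ by elements of $I$ lying in their kernels. Then they preserve $A_0$. We may also replace $h$ by a nonconstant multiple lying in $R\cap A_0$, and take $N$ suitable for both $A_0$ and $A$. The argument after~\eqref{eg} now shows that all the elements $g$ belong to $\Aut(A_0)$. So $\Phi(\Aut(A_0))$ is free of rank $|\KK|$.
\end{proof}

\begin{cor}\label{cunip}
The conclusion of Theorem~\ref{tfree} holds for every irreducible affine variety $X$ of dimension $n\ge3$ on which a unipotent group acts with an orbit of dimension at least two.
\end{cor}

\begin{proof}
A unipotent group has a chain of subgroups with steps of dimension one. One of these subgroups, say $H$, has two-dimensional general orbits. As $H$ is unipotent, $\KK(X)^H$ is the quotient field of $\KK[X]^H$, so this algebra has transcendence degree $n-2$. Take for $P$ and $E$ two elements of the Lie algebra of $H$ that are independent at a general point.
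\end{proof}

For example, the corollary applies to the underlying variety of a nontrivial connected semisimple group. It also applies to $Y\times\KK$ whenever $\dim Y\ge2$ and $Y$ has a nontrivial $\Ga$-action.

\begin{remark}
Replacing $P$ by $tP$ in~\eqref{eg} gives an algebraic family of automorphisms that joins $g$ to the identity. Therefore the neutral component of $\Aut(X)$ also maps onto a free group of rank $|\KK|$.
\end{remark}

\section{Wild automorphisms of toric varieties}\label{storic}

Let $X$ be an affine toric variety with acting torus $T$ and cone $\sigma$. A {\it root derivation} is an LND of $\KK[X]$ that is homogeneous with respect to $T$. Its kernel is spanned by the characters orthogonal to a ray of $\sigma$, and every ray occurs in this way. For non-degenerate $X$, a grading-preserving map that adds a monomial to a variable of the Cox ring induces the exponential of a root derivation, cf.\ \cite[Sec.~4]{Cox}.

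\begin{theor}\label{ttoric}
Let $X$ be a non-degenerate affine toric variety of dimension $n$.
\begin{enumerate}
\item If $n\le2$, then all automorphisms of $X$ are tame.
\item If $n\ge3$, then $\Aut(X)$ maps onto a free group of rank $|\KK|$, and the kernel contains all tame automorphisms and all algebraic subgroups.
\item If $n\ge3$, then $\Aut(X)$ has a $\Ga$-subgroup in which every element except the identity is wild.
\end{enumerate}
\end{theor}

\begin{proof}
(1) This is known \cite{AZ,Tr}, and we recall the argument for $n=2$. By \cite[Th.~5.1]{AG}, an automorphism lifts to an automorphism $(f_1,f_2)$ of $\KK[y_1,y_2]$ that normalizes the grading. If it is not affine, then by Jung's theorem \cite{Ju} the top form of one component, say $f_1$, equals that of $cf_2^k$ for some $c$ and $k$. So $f_1$ and $f_2^k$ have the same $\Cl(X)$-degree, and hence so do $y_1$ and $y_2^k$. The map $y_1\mapsto y_1-cy_2^k$ thus preserves the grading, and composition with it lowers $\deg f_1$. Constant terms are removed in the same way, with $k=0$. We end up with a linear map.

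(2) A linear map that normalizes the grading is a product of a permutation of the variables that normalizes the grading, a diagonal map and grading-preserving transvections. If a map $y_i\mapsto y_i+f$ normalizes the grading, then all monomials of $f$ have the degree of $y_i$. Hence the tame group is generated by $T$, by elements of finite order normalizing $T$, and by exponentials of root derivations. In particular, it is generated by algebraic subgroups.

Let $P$ and $E$ be root derivations for the two rays of a two-dimensional face of $\sigma$. Their common kernel is the algebra of the dual face, which has dimension $n-2$. So Theorem~\ref{tfree} applies.

(3) Put $A=\KK[X]$. No rigid degree function $\delta$ is $T$-invariant. Indeed, otherwise the filtration would be spanned by characters, and $\chi\mapsto\bar\chi$ would be an isomorphism $A\to\gr_\delta A$ identical on $R_\delta$. Then all root derivations would annihilate $R_\delta$. But their common kernel is $\KK$, while $R_\delta$ has transcendence degree $n-2>0$.

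For root derivations $D$ and $D'$, the torus $T$ acts on the finite set $S(D,D')$. Being divisible, it acts trivially. So this set is empty. The condition $S(D,D')=\varnothing$ is an $\Aut(A)$-invariant equivalence relation on LNDs, and we have shown that all root derivations lie in one class. Each generator of the tame group sends some root derivation to a root derivation, so it preserves this class. Thus $S(P,\psi\cdot P)=\varnothing$ for every tame $\psi$.

Now use the notation of Section~\ref{sfree} for the pair $P,E$ from (2). The multiplication of $P$ made there does not change its kernel. Take $a=(h-1)(h-2)$ and $b=1$. Then $\alpha=\exp(a^{-1}P)$, and $Q'=a^N(\alpha\cdot Q)$ is an LND of $A$. The function $\alpha\cdot\delta$ is rigid by Lemmas~\ref{lgr} and~\ref{lrig}, and $P$ has direction $L[V^d]$ at it. For $t\in\KK^\times$ put
$$
\psi_t=\exp(tQ')=\alpha\beta_t\alpha^{-1},\qquad\beta_t=\exp(ta^NQ).
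$$
The derivation $\psi_t\cdot P$ annihilates $\alpha\beta_t(v)$, where $v=e_{(0,d)}$. We have $Q^{d+1}v=0$, and for $k\le d$ the $\delta$-leading form of $Q^kv$ is a nonzero multiple of $U^{kq}V^{d-k}$. As $q\ge2$, the leading form of $\beta_t(v)$ is a multiple of $U^{dq}$. So $\psi_t\cdot P$ has direction $L[U^d]$ at $\alpha\cdot\delta$. Hence $S(P,\psi_t\cdot P)\ne\varnothing$, and $\psi_t$ is wild.
\end{proof}

\begin{example}
On the cone $x_1x_4=x_2x_3$ consider the root derivations
$$
P=x_3^2\Bigl(x_1\frac{\partial}{\partial x_2}+x_3\frac{\partial}{\partial x_4}\Bigr),\qquad
Q=x_2^2\Bigl(x_1\frac{\partial}{\partial x_3}+x_2\frac{\partial}{\partial x_4}\Bigr).
$$
Here $R=\KK[x_1]$, $C=\KK(x_1)[x_2,x_3]$, and $\delta$ is the total degree in $x_2,x_3$. One may take $h=x_1$ and $N=3$. The sets $Z_P$ and $Z_Q$ are empty, and $W(Q,P)=1$. For
$$
a=(x_1-1)(x_1-2),\qquad b=(x_1-3)(x_1-4)(x_1-5)
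$$
the letters $\pp_1=\qq_1$, $\pp_a$ and $\qq_b$ are the classes of a line with $0$, $2$ and $3$ marked points. They are distinct, so $\Phi(g)\neq1$ by Lemma~\ref{lword}. Thus the commutator of $\exp(b^3P/a)$ and $\exp(a^3Q/b)$ is an automorphism of the cone that is not a product of elements of algebraic subgroups.
\end{example}

The next theorem covers, in particular, degenerate toric varieties. Its two exceptions show that the assumption on LNDs in Theorem~\ref{tfree} cannot be omitted. By Theorem~\ref{ttoric}(1), neither can the assumption $n\ge3$.

\begin{theor}\label{tsph}
Let $X$ be an affine spherical variety of dimension $n\ge3$. If $X$ is isomorphic to $(\KK^\times)^n$ or $\KK\times(\KK^\times)^{n-1}$, then $\Aut(X)$ is generated by algebraic subgroups. Otherwise $\Aut(X)$ maps onto a free group of rank $|\KK|$.
\end{theor}

\begin{proof}
The automorphism group of $(\KK^\times)^n$ is generated by the torus and by $\mathrm{GL}_n(\ZZ)$, which is generated by involutions. For $\KK\times(\KK^\times)^{n-1}$ one needs, besides the torus and $\mathrm{GL}_{n-1}(\ZZ)$, the maps $(x,z)\mapsto(x+f(z),z)$ and $(x,z)\mapsto(\chi(z)x,z)$, where $\chi$ is a character. The former lie in $\Ga$-subgroups. The latter are products of two involutions of the form $(x,z)\mapsto(\chi'(z)x,z^{-1})$.

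The cone of any other toric variety has a two-dimensional face, and Theorem~\ref{tfree} applies as above. Suppose that $X$ is not toric, and let $H$ be a maximal unipotent subgroup of the acting reductive group. Then $H$ acts nontrivially. By Corollary~\ref{cunip} we may assume that its general orbits are curves. The algebra $\KK[X]^H$ is the semigroup algebra of the monoid of highest weights, which is finitely generated and saturated \cite{Ti}. The cone $\mathcal C$ of this monoid has dimension $n-1$.

Choose a simple root whose root vector $e$ acts nontrivially, and include $e$ in the corresponding $\mathfrak{sl}_2$-triple $(e,\kappa,f)$. Then $\Ker e=\KK[X]^H$, since both subalgebras are algebraically closed and have transcendence degree $n-1$. The coroot $\kappa$ is non-negative on $\mathcal C$ and is not identically zero. So $\mathcal C$ has a facet. If $\kappa$ vanishes on this facet, then $\Ker e\cap\Ker f$ has transcendence degree $n-2$, and Theorem~\ref{tfree} applies.

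Otherwise take a highest weight vector $F$ whose weight $\lambda$ lies in the facet and satisfies $\lambda(\kappa)>0$. Since $e(fF)=\lambda(\kappa)F$, we have $\KK[X]_F=(\KK[X]^H)_F[s]$ with $s=fF$. The toric variety $\Spec(\KK[X]^H)_F$ is not a torus, so its algebra has an LND $D$. Extend it by $Ds=0$. After multiplication by a power of $F$, the derivations $D$ and $\partial/\partial s$ preserve $\KK[X]$ and satisfy the condition of Theorem~\ref{tfree}.
\end{proof}

\section{Appendix. A toric degeneration of a surface}\label{sapp}

Here we prove Proposition~\ref{psurf}. It is an algebraic counterpart of the description of surfaces with two $\Ga$-actions by zigzags and their reversions, see \cite{Gi} and \cite{BD1}. The proof below does not use that description.

\begin{proof}[Proof of Proposition~\ref{psurf}]
The field $L$ is algebraically closed in $C$. The algebra $\Ker P$ is normal of transcendence degree one, and it is finitely generated by Zariski's finiteness theorem. So it defines a smooth geometrically irreducible affine curve. After an extension of scalars, $\exp(\tau E)$ gives a nonconstant map from the affine line to this curve. Hence the curve is a form of the affine line, and in characteristic zero this means that $\Ker P=L[v]$. Choose $s\in C$ with $\deg_Ps=1$. Then
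$$
C\subseteq L(v)[s]\subseteq L((v^{-1}))[s].
$$

{\it Leading monomials.} Let $M$ be the lattice of exponents of the monomials $\chi^m=s^kv^j$, $k,j\in\ZZ$. Order it first by $k$ and then by $j$. Let $\Sigma_0\subset M$ be the semigroup of leading exponents of elements of $C$. It generates $M$, since $s,v\in C$.

Expand $E=E(v)\,\partial/\partial v+E(s)\,\partial/\partial s$ into $M$-homogeneous terms. Let $E_0$ be the highest term, and let $\epsilon\in M$ be its degree. It sends the leading term of $f$ either to that of $Ef$ or to zero. So $E_0$ is an LND of $L[\Sigma_0]$. The map $m\mapsto\deg_{E_0}\chi^m$ extends from $\Sigma_0$ to a linear form $\rho_2\colon M\to\ZZ$ with $\rho_2(\epsilon)=-1$. Let $\rho_1\colon M\to\ZZ$ be the exponent of $s$.

The leading exponent $m_0$ of an element of $\Ker E\setminus L$ satisfies $\rho_1(m_0)>0=\rho_2(m_0)$. Therefore $(\rho_1,\rho_2)$ identifies $M$ with a sublattice of $\ZZ^2$ as in Section~\ref{sdeg}. Write $\chi^m=U^{\rho_1(m)}V^{\rho_2(m)}$. Then $v=V^d$ and $\Sigma_0\subseteq\Sigma$. Our order becomes the lexicographic one, so $\Sigma$ is well ordered. Consequently, if we choose an element of $C$ with each possible leading exponent, we get a basis of $C$.

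The algebra $L[\Sigma]$ is finite over $L[v,\chi^{m_0}]$. So the same is true for $L[\Sigma_0]$, and $\Sigma_0$ is finitely generated. Suppose that an ideal of $C$ has nonzero intersections with $\Ker P$ and $\Ker E$. Then its leading exponents include a point on each axis, and hence all but finitely many points of $\Sigma_0$. This proves the last assertion of the proposition.

The algebras $L[\Sigma_0]$ and $L[\Sigma]$ become equal after inverting $v$. They also become equal after inverting $\chi^{m_0}$. Indeed, the elements $m+\rho_2(m)\epsilon$ with $m\in\Sigma_0$ belong to $\Sigma_0$ and generate the group $\Ker\rho_2$, and $\rho_2$ takes the value $1$ on $\Sigma_0$. Thus $L[\Sigma]/L[\Sigma_0]$ is finite-dimensional.

\smallskip
{\it The equality $\Sigma_0=\Sigma$.} A nonzero form $k_1\rho_1+k_2\rho_2$ with integers $k_i\ge0$ defines a degree function on $L((v^{-1}))[s]$, which we denote by the same symbol. Take finitely many elements of $C$ whose leading exponents generate $\Sigma_0$. For $w=l\rho_1+\rho_2$ with $l$ large, their $w$-leading forms are their leading terms. Suitable products of these elements form a basis of $C$, so $\gr_wC=L[\Sigma_0]$.

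Consider the Rees algebra
$$
\mathcal R=\bigoplus_{k\ge0}\{f\in C: w(f)\le k\}\,t^k,\qquad \mathcal R/t\mathcal R=L[\Sigma_0].
$$
It is finitely generated of dimension three, and it is normal because $C$ is normal and $w$ is a degree function. The surface $Y=\Proj\mathcal R$ is normal, projective and rational. The group $H^1(Y,\mathcal O_Y)$ embeds into the corresponding group of a resolution of $Y$, so it is zero.

Let $H^i_+$ denote local cohomology with support in the ideal of elements of positive degree. We have $H^1_+(\mathcal R)=0$ by normality, and $H^2_+(\mathcal R)_0=H^1(Y,\mathcal O_Y)=0$. Multiplication by $t$ gives exact sequences
$$
0\to H^1_+(L[\Sigma_0])_k\to H^2_+(\mathcal R)_{k-1}\to H^2_+(\mathcal R)_k\to H^2_+(L[\Sigma_0])_k .
$$
The module $H^2_+(L[\Sigma_0])=H^2_+(L[\Sigma])$ is a direct summand of $H^2_+(L[U,V])$, so it is concentrated in negative degrees. By induction, $H^2_+(\mathcal R)_k=0$ for all $k\ge0$. Hence $H^1_+(L[\Sigma_0])=L[\Sigma]/L[\Sigma_0]$ vanishes in positive degrees, that is, $\Sigma_0=\Sigma$.

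\smallskip
{\it The basis $e_m$.} Take $f\in C$ with leading term $\chi^m$. Suppose that $f$ contains a monomial $\chi^{m'}$ with $\rho_2(m')>\rho_2(m)$, and take the largest such $m'$. It belongs to $\Sigma$, so we can remove it by subtracting an element of $C$ with leading exponent $m'$. This process stops, because $\Sigma$ is well ordered. We obtain an element $e_m$ with leading term $\chi^m$, all of whose exponents $m'$ satisfy $\rho_1(m')\le\rho_1(m)$ and $\rho_2(m')\le\rho_2(m)$.

Put $\delta=\rho_1+\rho_2$. For each of the functions $\rho=\rho_1,\rho_2,\delta$ we have
\begin{equation}\label{emax}
\rho\Bigl(\sum c_me_m\Bigr)=\max\{\rho(m):c_m\ne0\}.
\end{equation}
Indeed, the monomial of the largest $m$ attaining this maximum occurs in only one summand. It follows that $\gr_\delta C=L[\Sigma]$ and $\bar e_m=\chi^m$. Also, $\deg_P=\rho_1$.

\smallskip
{\it Adapted derivations.} Put $u=e_{(d,0)}$ and $C_k=\{f\in C:\rho_2(f)\le k\}$. The leading term of $ue_m$ is $\chi^{m+(d,0)}$. Together with~\eqref{emax}, this shows that $C_0=L[u]$ and that each $C_k/C_{k-1}$, $k\ge0$, is a free $L[u]$-module of rank one. Take $z\in C$ with $\rho_2(z)=1$. Then $L(u)\otimes_{L[u]}C=L(u)[z]$, and $\rho_2$ is the degree in $z$. A multiple $Q$ of $\partial/\partial z$ by a suitable nonzero polynomial in $u$ preserves $C$. It is an LND with $\deg_Q=\rho_2$. This proves (b), and (a) follows from~\eqref{emax}.

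It remains to find an LND adapted to a direction that contains a power of $U+cV$, $c\ne0$. In this case $(-1,1)\in M$, so $s=UV^{jd-1}$ for some $j\ge1$. Repeat the construction with
$$
s'=s+cv^j=(U+cV)V^{jd-1}
$$
in place of $s$. The leading exponents do not change. Hence neither do the primitive forms $\rho_1,\rho_2$ that define the cone of $\Sigma$. The function $\delta$ does not change either, since the substitution is $\delta$-homogeneous. In $\gr_\delta C$ the variable $U$ is replaced by $U+cV$. So the new derivation $Q$ is adapted to the given direction, and $\delta$ is toric.
\end{proof}

\end{document}
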